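\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

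\title{Tamagawa numbers of Fano varieties of large height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^{N-1}$ be a smooth Fano variety over $\Q$, of dimension $n$ and degree $e$, whose anticanonical class is $r$ times the hyperplane class. We bound Peyre's Tamagawa number $\tau(X)$ by a negative power of the height $H(X)$ of the Chow form of $X$. Consequently, for fixed $N,n,e,r$, only finitely many $X$ have Tamagawa number above a given positive bound. Elsenhans and Jahnel had proved this for diagonal cubic surfaces and diagonal quartic threefolds.

When $X$ is K-semistable, we obtain $\tau(X)\lesssim H(X)^{-r/((n+1)e)+\eps}$, and this exponent is optimal. For smooth cubic surfaces it is $-1/9$. We also bound the singular series of a nonsingular form in terms of its coefficients.

The main tool is an estimate for the product of the real and $p$-adic volumes of a Calabi--Yau pair which moves in an algebraic family.
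\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the Tamagawa number $\tau(X)$ of a Fano variety $X$ which varies in a family. This number is the main factor of the leading constant in the Manin--Peyre conjecture \cite{Pey95}. We begin with its definition.

Fix integers $n,e\geq1$ and $N\geq n+2$, and a rational number $r>0$ with denominator $m_0$. Let $\cF=\cF(N,n,e,r)$ be the set of smooth, geometrically integral, closed subvarieties $X\subset\PP^{N-1}_\Q$ of dimension $n$ and degree $e$ such that $-K_X\sim_\Q rA$, where $A$ is the hyperplane class. Every smooth Fano variety over $\Q$ lies in such a set, through a pluri-anticanonical embedding. The \emph{height} $H(X)$ is the largest absolute value of a coefficient of the Chow form of $X$, scaled to have coprime integer coefficients.

The Picard group of a Fano variety is torsion free, so $\omega_X^{m_0}(m_0r)$ has a nowhere vanishing section $\theta$. Write it locally as $g\cdot\ell^{m_0r}(dz_1\wedge\dots\wedge dz_n)^{m_0}$, with $\ell$ a linear form. For each place $v$ of $\Q$, put $\|x\|_v=\max_i|x_i|_v$ and define a measure on $X(\Q_v)$ by
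\begin{equation}\label{eq:mu}
\mu_v:=|g|_v^{1/m_0}\left(\frac{|\ell(x)|_v}{\|x\|_v}\right)^{r}|dz_1\cdots dz_n|_v .
\end{equation}
Consider the Artin $L$-function of $\Pic(X_{\overline\Q})\otimes\Q$. Let $L_p(X)$ be the value at $1$ of its Euler factor at $p$, and let $L^*(X)$ be its leading coefficient at $1$. We set
\begin{equation}\label{eq:tau}
\tau(X):=L^*(X)\,\mu_\infty(X(\R))\prod_p\frac{\mu_p(X(\Q_p))}{L_p(X)} .
\end{equation}
By the product formula, $\tau(X)$ does not depend on $\theta$.

\medskip
Batyrev and Tschinkel proposed that, in a fibration, the reciprocal of the Tamagawa number of a fiber should be comparable to a height function on the base \cite[Conjecture 3.5.1]{BT98}. In this exact form the conjecture is false \cite{FL19}, and it can fail even if a factor $H^\eps$ is allowed \cite{DG18}. What remains is the question whether $1/\tau$ grows at least like a power of the height. In particular, does $1/\tau$ share the basic finiteness property of a height function?

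Elsenhans and Jahnel answered this for diagonal quartic threefolds \cite{EJ07} and diagonal cubic surfaces \cite{EJ10}. For the surface $\sum a_ix_i^3=0$ they proved
\begin{equation}\label{eq:EJ}
\tau(X)\lesssim_\eps H(1/a_0:\dots:1/a_3)^{-1/3+\eps},
\end{equation}
by estimating each factor of \eqref{eq:tau} explicitly. As far as we know, the finiteness property has been open even for the family of all smooth cubic surfaces. The difficulty is that $\mu_p(X(\Q_p))$ may be as large as a power of $p$ when the reduction of $X$ is very singular, and this may happen at many places at once.

A second line of work links volumes and heights to K-stability. Andreasson and Berman \cite{AB} conjectured a sharp upper bound for the \emph{complex} volume of a K-semistable arithmetic Fano variety in terms of its height. They proved it for a class of toric varieties and, in a sequel, for diagonal hypersurfaces. Berman \cite{Ber} related their conjecture to Peyre's constant and to the work of Elsenhans and Jahnel, and asked whether the real volume obeys similar bounds.

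We prove the finiteness property for all of $\cF$. In Theorem~\ref{thm:main} (proved in \S\ref{sec:upper}) we bound $\tau(X)$ by an explicit negative power of $H(X)$. In Proposition~\ref{prop:sharp} and Theorem~\ref{thm:hyp} (both proved in \S\ref{sec:cons}) we show that this power is optimal in the K-semistable case, and apply the bound to hypersurfaces. The underlying estimate, for Calabi--Yau pairs, is Theorem~\ref{thm:CY} (proved in \S\ref{sec:CY}).

\subsection{Main results}

\subsubsection{An upper bound on $\tau$}
The exponent involves the stability threshold $\delta(X)>0$ of $X_{\overline\Q}$, which is recalled in \S\ref{sub:delta}. The variety $X$ is K-semistable exactly when $\delta(X)\geq1$.

\begin{thm}\label{thm:main}
Let $0<\rho\leq1$ and $\eps>0$. Every $X\in\cF(N,n,e,r)$ with $\delta(X)\geq\rho$ satisfies
\begin{equation}\label{eq:main}
\tau(X)\lesssim H(X)^{-\frac{\rho r}{(n+1)e}+\eps},
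\end{equation}
where the implied constant depends only on $N,n,e,r,\rho$ and $\eps$.
\end{thm}

Since $\delta$ is bounded from below on $\cF$, we obtain a statement with no stability hypothesis.

\begin{cor}[Finiteness]\label{cor:finite}
Let $c=\min\{\frac{r}{(n+1)e},\frac1{e^2}\}$. Then $\tau(X)\lesssim_\eps H(X)^{-c+\eps}$ for all $X\in\cF$. In particular:
\begin{enumerate}
\item For every $a>0$, only finitely many $X\in\cF$ satisfy $\tau(X)\geq a$.
\item Let $S$ be a quasi-projective variety and let $\cX\subset\PP^{N-1}\times S$ be a smooth family whose fibers over $S(\Q)$ lie in $\cF$. Suppose that the map sending $s$ to the Chow form of $X_s$ has finite fibers. Then $\tau(X_s)\lesssim H(s)^{-c'}$ on $S(\Q)$, for some $c'>0$.
\end{enumerate}
\end{cor}

For $\rho=1$ the exponent in \eqref{eq:main} cannot be improved, even among the projective transforms of a single variety.

\begin{prop}\label{prop:sharp}
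Let $X_0\in\cF$ satisfy $\tau(X_0)>0$. Then there are infinitely many varieties $X=gX_0$, with $g\in\mathrm{GL}_N(\Q)$, such that $\tau(X)\gtrsim_{X_0}H(X)^{-\frac{r}{(n+1)e}}$.
\end{prop}

\subsubsection{Hypersurfaces and the singular series}
Let $F\in\Z[x_1,\dots,x_N]$ be a nonsingular form of degree $d$ with coprime coefficients. Write $\|F\|$ for the largest absolute value of a coefficient, and $X_F$ for the hypersurface $F=0$. The singular series of $F$ is
\[
\mathfrak S(F):=\prod_p\sigma_p,\qquad \sigma_p:=\lim_{k\to\infty}p^{-k(N-1)}\#\{x\in(\Z/p^k\Z)^N:F(x)=0\}.
\]

\begin{thm}\label{thm:hyp}
Let $N>d\geq2$. Put $\gamma=\frac{N-d}{d(N-1)}$ if $X_F$ is K-semistable, and $\gamma=1/d^2$ otherwise. Then:
\begin{enumerate}
\item $\tau(X_F)\lesssim_{N,\eps}\|F\|^{-\gamma+\eps}$.
\item If $N\geq\max\{5,d+2\}$, then $\mathfrak S(F)\lesssim_{N,\eps}\|F\|^{1-\gamma+\eps}$.
\end{enumerate}
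For each $N$ and $d$, the value $\frac{N-d}{d(N-1)}$ is optimal in both statements.
\end{thm}

\begin{rem}\
\begin{enumerate}
\item Every smooth $X_F$ is known to be K-semistable if $d=2$, if $N-d\leq2$, if $N\leq6$, or if $N-2\geq(N-d)^3$; see \cite{AZ22}, \cite{AZ23} and the references there. Thus the optimal value of $\gamma$ is $1/9$ for all smooth cubic surfaces, $1/6$ for all smooth cubic threefolds, and $1/16$ for all smooth quartic threefolds.
\item For diagonal cubic surfaces, \eqref{eq:EJ} is more precise than Theorem~\ref{thm:hyp}. In terms of $\|F\|$ it gives the same exponent $1/9$.
\item Peyre's constant is at most $\alpha(X)\beta(X)\tau(X)$, and the factors $\alpha$ and $\beta$ take finitely many values on hypersurfaces of given dimension. Hence Item (1) of Theorem~\ref{thm:hyp} also holds for Peyre's constant.
\end{enumerate}
\end{rem}

\subsubsection{Volumes of Calabi--Yau pairs}
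A rational $m$-canonical form $\Omega=g\,(dz_1\wedge\dots\wedge dz_n)^m$ on a smooth $\Q$-variety $X$ defines measures $|\Omega|_v=|g|_v^{1/m}|dz|_v$ on $X(\Q_v)$. It also defines a measure $|\Omega|_\C$ on $X(\C)$, with density $|g|^{2/m}$ relative to Lebesgue measure. We treat the real and complex volumes together, and write
\begin{equation}\label{eq:vol}
\vol_p(\Omega):=\int_{X(\Q_p)}|\Omega|_p,\qquad
\vol_\infty(\Omega):=\int_{X(\R)}|\Omega|_\infty+\Big(\int_{X(\C)}|\Omega|_\C\Big)^{1/2}.
\end{equation}

\begin{defn}
Let $S$ be a quasi-projective variety. A \emph{klt family} over $S$ is a smooth projective morphism $\cX\to S$, with geometrically connected fibers of dimension $n$, together with a section $\sigma$ of $\omega_{\cX/S}^{-m}$ for some $m\geq1$. We require that $\sigma_s\neq0$ and that the pair $(X_s,\frac1m\Div\sigma_s)$ is klt, for every geometric point $s$. We put $\Omega=1/\sigma$.
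\end{defn}

\begin{thm}\label{thm:CY}
Let $(\cX,\sigma)$ be a klt family over $S$. There are $C>0$ and positive integers $q(s)\leq CH(s)^C$, for $s\in S(\Q)$, with the following property. For every $\eps>0$, every $s\in S(\Q)$ and every positive multiple $q$ of $q(s)$,
\[
\vol_\infty(\Omega_s)\prod_{p\mid q}\vol_p(\Omega_s)\lesssim_\eps(qH(s))^\eps .
\]
\end{thm}

The volume $\vol_v(\Omega_s)$ is a fiber integral, and its growth as the fiber degenerates is governed by log canonical thresholds. We bound it, up to logarithmic factors and uniformly in $v$, by $e^{-\lambda_v(s)}$, where $\lambda_v$ is a local height for the moduli divisor in the canonical bundle formula. That divisor is nef by the work of Kawamata \cite{Kaw98} and Ambro \cite{Amb04}, which controls the product over all places.

Over $\C$ and a one-dimensional base, fiber integrals of this kind are analyzed in \cite{BoJ17}. Logarithmic bounds for $p$-adic pushforwards by flat maps with semi-log-canonical fibers are given in \cite[Theorem 4.12]{CGH23} and \cite[\S6]{GHS}. Our local estimate uses the change of variables from \cite[\S4]{GHS}, in which a map is completed, by means of a non-vanishing minor, to a map with boundedly many preimages. We apply it to the logarithmic differential.

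To deduce Theorem~\ref{thm:main}, we show that a variety of large height has a basis of $H^0(X,kA)$ whose product is very small on $X(\C)$. The bound on $\delta(X)$ ensures that the divisor of this product can be completed to a klt Calabi--Yau pair, to which Theorem~\ref{thm:CY} applies. This is an arithmetic version of the use of basis type divisors by Codogni--Patakfalvi \cite{CP21} and Xu--Zhuang \cite{XZ20} in their work on the CM line bundle.

\subsection{Further questions}
We do not obtain the optimal exponent for every smooth Fano hypersurface. It would follow from the conjecture that all of them are K-semistable.

\begin{question}
Can Theorem~\ref{thm:hyp} be proved with $\gamma=\frac{N-d}{d(N-1)}$ for all nonsingular $F$, without deciding K-semistability?
\end{question}

Our constants are not effective, and we do not treat singular fibers, which are allowed in \cite{BT98}.

\begin{question}
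Does Corollary~\ref{cor:finite}(2) extend to all the $\mathcal L$-primitive fibrations of \cite{BT98}?
\end{question}

\subsection{Conventions}
\begin{enumerate}
\item Varieties are integral and defined over $\Q$, unless stated otherwise. A quasi-projective variety comes with an embedding in a projective space. We write $H$ for the resulting height of rational points, and $h=\log H$.
\item We write $f\lesssim g$ if $f\leq Cg$ for a constant $C$, and $f\asymp g$ if also $g\lesssim f$. Constants may depend on the family under discussion and on $\eps$. They never depend on the member of the family or on the place $v$.
\item The Haar measure on $\Q_p$ gives $\Z_p$ mass $1$.
\item We use freely that $C^{\omega(q)}\lesssim q^\eps$ and $d(q)\lesssim q^\eps$, where $\omega(q)$ and $d(q)$ count the prime divisors and the divisors of $q$.
\end{enumerate}

\section{Preliminaries: heights, thresholds and toroidal models}

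\subsection{Heights}

\begin{lem}\label{lem:heights}
Let $\phi:S\to S'$ be a morphism of quasi-projective varieties. Then $h(\phi(s))\lesssim1+h(s)$ on $S(\Q)$. If $\phi$ has finite fibers, then also $h(s)\lesssim1+h(\phi(s))$.
\end{lem}

\begin{proof}
By Noetherian induction, it suffices to argue on a dense open subset of $S$. There $\phi$ is given by homogeneous polynomials, which proves the first claim. If $\phi$ has finite fibers, then on a dense open subset each affine coordinate of $s$ is a root of a non-zero polynomial whose coefficients are fixed polynomials in the coordinates of $\phi(s)$. The second claim follows.
\end{proof}

We use the following standard facts on local heights; see \cite[Chapter 2]{BG06} and \cite[Chapter 10]{Lan83}. An \emph{adelic constant} is a family of real numbers $c_v\geq1$ with $c_p=1$ for almost all $p$.
\begin{enumerate}
\item[(H1)] Let a projective variety $Y$ be covered by finitely many affine open sets $V$. There are closed subsets $V_v\subset V(\Q_v)$ which together cover $Y(\Q_v)$, such that each regular function on $V$ is bounded on the sets $V_v$ by an adelic constant. The same holds with $\C$ in place of $\R$.
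\item[(H2)] A $\Q$-divisor $M$ on a smooth projective variety $T$ has local heights $\lambda_v$, and $h_M=\sum_v\lambda_v$ is a height function for $M$ on $(T\setminus\Supp M)(\Q)$. Suppose that $f:Y\to T$ maps $V$ into an affine open set on which $mM=\Div g$. Then $|g\circ f|_v^{1/m}$ and $e^{-\lambda_v\circ f}$ agree on $V_v\setminus f^{-1}(\Supp M)$ up to a factor bounded above and below in terms of an adelic constant.
\item[(H3)] If $M$ is nef, then $h_M\geq-\eps h-O_\eps(1)$. Indeed, $M+\eps\cO(1)$ is ample for rational $\eps>0$.
\end{enumerate}

\begin{thm}[{\cite[Theorem 4]{KM76}}]\label{thm:KM}
Let $\pi:\cX\to Z$ be a flat family of $n$-dimensional closed subschemes of $\PP^{N-1}$ over a projective variety $Z$. There are line bundles $\Lambda_0,\dots,\Lambda_{n+1}$ on $Z$ such that, for all large $k$,
\[
\det\pi_*\cO_\cX(k)\cong\bigotimes_{i=0}^{n+1}\Lambda_i^{\binom ki}.
\]
Moreover, $\Lambda_{n+1}$ is the pullback of $\cO(1)$ by the morphism which sends a point of $Z$ to the Chow form of its fiber.
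\end{thm}

\subsection{The stability threshold}\label{sub:delta}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $0$, let $A$ be ample, and put $N_k=h^0(X,kA)$. A \emph{$k$-basis type divisor} is a divisor $\frac1{kN_k}\sum_i\Div G_i$, where $G_1,\dots,G_{N_k}$ is a basis of $H^0(X,kA)$. Let $\delta_k(X;A)$ be the infimum of the log canonical thresholds of these divisors.

\begin{thm}\label{thm:delta}\
\begin{enumerate}
\item \textup{(\cite{FO18}, \cite{BJ20})} The limit $\delta(X;A)=\lim_k\delta_k(X;A)$ exists, and $\delta(X;jA)=\delta(X;A)/j$. A Fano variety is K-semistable if and only if $\delta(X):=\delta(X;-K_X)\geq1$.
\item \textup{(\cite[Theorem B]{BL22})} In a smooth projective polarized family over a normal base, the stability threshold of the geometric fibers is lower semicontinuous in the Zariski topology.
\item \textup{(\cite[Theorem 3.1]{AZ23})} If $n=\dim X\geq2$ and $A$ is very ample, then $\delta(X;A)\geq(n+1)/(A^n)$.
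\end{enumerate}
\end{thm}

The bound in \cite{AZ23} has an additional factor, the Seshadri constant of $A$ on a smooth surface section through a given point. This factor is at least $1$ since $A$ is very ample.

We also need two standard properties of klt pairs (see \cite[\S9.2, \S9.5]{Laz04}). First, in a smooth projective family with an effective $\Q$-divisor containing no fiber, the klt fibers form a Zariski open subset of the base. Second, a klt pair remains klt when we add a general member of a base point free system with a coefficient less than $1$.

\subsection{The canonical bundle formula and toroidalization}
Let $f:Y\to T$ be a surjective morphism with connected fibers between smooth projective varieties over $\overline\Q$. Let $\Delta$ be a $\Q$-divisor on $Y$ with $K_Y+\Delta\sim_\Q0$, which is effective and klt on the generic fiber. Fix a non-zero rational top form $\eta$ on $T$.

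For a prime divisor $P$ on a birational model $T'\to T$, let $t_P$ be the log canonical threshold of the pullback of $P$ over the generic point of $P$, with respect to the crepant pullback of $(Y,\Delta)$. The \emph{moduli divisor} on $T'$ is
\begin{equation}\label{eq:moduli}
M_{T'}:=-\Div\eta-\sum_P(1-t_P)P=\sum_P(t_P-1-\ord_P\eta)P .
\end{equation}

\begin{thm}[{\cite[Theorem 0.2]{Amb04}}]\label{thm:ambro}
There is a proper birational morphism $T'\to T$ such that $M_{T'}$ is a nef $\Q$-Cartier divisor, whose pullback to every higher model $T''\to T'$ is $M_{T''}$.
\end{thm}

If the data are defined over $\Q$, we may take $T'$ smooth, projective and defined over $\Q$, since such models dominate all others. Then $M_{T'}$ is Galois invariant by \eqref{eq:moduli}.

\begin{thm}[{\cite[Theorem 1.1]{ADK13}}]\label{thm:ADK}
Let $Y_1\to T_1$ be a dominant morphism of projective varieties over $\Q$, and let $Z\subsetneq Y_1$ be closed. There are birational morphisms $Y\to Y_1$ and $T\to T_1$ from smooth projective varieties, a compatible morphism $f:Y\to T$, and strict normal crossings divisors $D\subset Y$ and $\Sigma\subset T$, such that:
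\begin{enumerate}
\item $Y\setminus D$ maps isomorphically onto an open subset of $Y_1\setminus Z$;
\item $f:(Y,D)\to(T,\Sigma)$ is toroidal.
\end{enumerate}
\end{thm}

A toroidal morphism is given by monomials in suitable formal coordinates, and the matrix of exponents has full rank. Hence $f^{-1}(\Sigma)\subset D$, and $f^*\Omega^1_T(\log\Sigma)$ is a subbundle of $\Omega^1_Y(\log D)$. We use nothing else about toroidal morphisms.

\section{Volumes of Calabi--Yau pairs: proof of Theorem \ref{thm:CY}}\label{sec:CY}

A klt family restricts to a klt family over any subvariety of $S$. By Noetherian induction, it is therefore enough to prove the theorem over a dense open subset of $S$. If $S$ is not geometrically integral, its smooth locus has no rational points. So we assume that $S$ is smooth, affine and geometrically integral. Replacing $\sigma$ by a power does not change the volumes, and we do so when convenient.

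\subsection{A toroidal model}

\begin{lem}\label{lem:model}
There are a morphism $f:Y\to T$ of smooth projective varieties, birational to $\cX\to S$, strict normal crossings divisors $D\subset Y$ and $\Sigma\subset T$, and a nef $\Q$-divisor $M$ on $T$, with the following properties.
\begin{enumerate}
\item $U:=Y\setminus D$ is an open subset of $\cX$, and $f(U)\subset T\setminus\Sigma$.
\item The sheaf $\cC:=\Omega^1_Y(\log D)/f^*\Omega^1_T(\log\Sigma)$ is locally free of rank $n$.
\item After replacing $\sigma$ by a power, $mM$ is integral, and the divisor of $\Omega$ as a rational section of $(\det\cC)^m$ satisfies
\begin{equation}\label{eq:divisor}
\Div\Omega\geq f^*(mM)+D_{\mathrm{hor}},
\end{equation}
where $D_{\mathrm{hor}}$ is the sum of the components of $D$ which dominate $T$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth projective compactification $Y_0\to T_0$ of $\cX\to S$, and a non-zero rational top form $\eta$ on $T_0$. Then $\Omega\otimes\eta^m$ is a rational $m$-canonical form on $Y_0$. Put $\Delta=-\frac1m\Div(\Omega\otimes\eta^m)$. We have $K_{Y_0}+\Delta\sim_\Q0$, and $\Delta$ restricts to $\frac1m\Div\sigma$ on the generic fiber. The log discrepancy of a prime divisor $Q$ over $Y_0$ with respect to $(Y_0,\Delta)$ is
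\[
a(Q)=1+\tfrac1m\ord_Q(\Omega\otimes\eta^m).
\]

Theorem~\ref{thm:ambro} gives a model $T_1\to T_0$ with a nef moduli divisor $M$. (If $S$ is a point, take $M=0$.) Let $Y_1$ be the closure of the graph of $Y_0\dashrightarrow T_1$. Choose a closed subset $Z\subsetneq Y_1$ which contains the preimage of $\Supp M$, and whose complement is an open subset of $\cX\setminus\{\sigma=0\}$. Apply Theorem~\ref{thm:ADK} and pull $M$ back to $T$. This gives (1) and (2).

On $U$, the sheaf $\cC=\Omega^1_{U/T}$ is a quotient of $\Omega^1_{U/S}$ of the same rank, so the two agree. By the choice of $Z$, both sides of \eqref{eq:divisor} are thus supported on $D$. We compare their coefficients along a geometric component $Q$ of $D$. Since $\det\cC=\omega_Y(D)\otimes f^*\omega_T(\Sigma)^{-1}$, the coefficient of $Q$ in $\frac1m\Div\Omega$ is
\begin{equation}\label{eq:coefficient}
a(Q)-\ord_Q f^*(\Div\eta+\Sigma).
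\end{equation}

If $Q$ dominates $T$, this equals $a(Q)$, which is positive because the generic fiber is klt. The coefficient of $Q$ in $\Div\Omega$ is then a positive integer, as required.

Otherwise $\ord_Q$ restricts to a non-trivial discrete valuation on the function field of $T$. The residue field of this valuation has transcendence degree at least $(\dim Y-1)-n=\dim T-1$. So the valuation is $c\cdot\ord_P$, for some $c>0$ and some prime divisor $P$ on a model of $T$. The definition of $t_P$, together with \eqref{eq:moduli} and Theorem~\ref{thm:ambro}, gives
\[
a(Q)\geq c\,t_P=c\,(1+\ord_P\eta)+\ord_Qf^*M .
\]
A local generator of $\omega_T(\Sigma)$ has at most a simple pole along $P$, as $\Sigma$ has normal crossings. Hence $\ord_Qf^*(\Div\eta+\Sigma)\leq c\,(1+\ord_P\eta)$. Therefore \eqref{eq:coefficient} is at least $\ord_Qf^*M$, which proves (3).
\end{proof}

\subsection{The local estimate}
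Fix a projective embedding of $T$. Choose a form $\Phi$ of degree $b\geq1$ with integer coefficients, not identically zero on $T$, such that:
\begin{itemize}
\item $\Phi$ vanishes on $\Supp M$, and on the image of each component of $D$ which does not dominate $T$;
\item $T^\circ:=T\setminus\{\Phi=0\}$ is identified with an open subset of $S$, and $U\cap X_s$ is dense in $X_s$ for all $s\in T^\circ$.
\end{itemize}
By Lemma~\ref{lem:heights}, we may replace $S$ by $T^\circ$ and measure heights in the chosen embedding of $T$. We represent $s\in T^\circ(\Q)$ by a vector of coprime integers, and put
\[
l_p(s):=\ord_p\Phi(s),\qquad l_\infty(s):=h(s).
\]
Let $\lambda_v$ be local heights for $M$.

\begin{lem}\label{lem:local}
There is $C>0$ such that, for all places $v$ and all $s\in T^\circ(\Q)$,
\[
\vol_v(\Omega_s)\leq C\,(1+l_v(s))^n\,e^{-\lambda_v(s)} .
\]
\end{lem}

\begin{proof}
Near a closed point of $Y$, choose regular parameters $x_i$ which include equations for the components of $D$ through the point. The forms $dx_i/x_i$ for these equations, and $dx_i$ for the other parameters, give a basis of $\Omega_Y^1(\log D)$. Some $n$ of them give a basis of $\cC$. Thus $Y$ is covered by finitely many affine open sets $V$ with the following data.
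\begin{enumerate}
\item[(a)] There are $z_1,\dots,z_n\in\cO(V)$ and a partition $\{1,\dots,n\}=J_0\sqcup J_1\sqcup J_2$. For $j\in J_1\cup J_2$, the $z_j$ are equations of distinct components of $D$. These dominate $T$ for $j\in J_1$, and do not for $j\in J_2$.
\item[(b)] The forms $\xi_j=dz_j$ for $j\in J_0$, and $\xi_j=dz_j/z_j$ for $j\in J_1\cup J_2$, give a basis of $\cC$ on $V$.
\item[(c)] $f(V)$ lies in an affine open set on which $mM=\Div g$, and on which some homogeneous coordinate $s_i$ does not vanish.
\end{enumerate}
By \eqref{eq:divisor} and the choice of $\Phi$, there are regular functions $u$ and $u_j$ on $V$ with
\[
\Omega=u\cdot(g\circ f)\cdot\prod_{j\in J_1}z_j\cdot(\xi_1\wedge\dots\wedge\xi_n)^m,
\qquad(\Phi/s_i^b)\circ f=u_jz_j\quad(j\in J_2).
\]

Take the sets $V_v$ from (H1), and put $B=V_v\cap U\cap f^{-1}(s)$. As $V$ varies, these sets cover $X_s(\Q_v)$ up to a set of measure zero. Put $\phi_v=|\Phi(s)|_v/\|s\|_v^b$. By (H1) and (H2), there is an adelic constant $(c_v)$ such that on $B$ we have
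\[
|z_j|_v\leq c_v\quad\text{for all }j,\qquad|z_j|_v\geq\phi_v/c_v\quad\text{for }j\in J_2,
\]
and
\[
|\Omega_s|_v\leq c_v\,e^{-\lambda_v(s)}\prod_{j\in J_1}|z_j|_v^{1/m-1}\prod_{j\in J_2}|z_j|_v^{-1}\cdot|dz_1\cdots dz_n|_v .
\]

By (b), the map $(f,z):U\cap V\to T\times\mathbb A^n$ is \'etale. Its geometric fibers therefore have at most $\nu$ points, for some constant $\nu$. So $z:B\to\Q_v^n$ is at most $\nu$-to-one, and a change of variables gives
\[
\int_B|\Omega_s|_v\leq\nu c_v\,e^{-\lambda_v(s)}\,I_0^{|J_0|}I_1^{|J_1|}I_2^{|J_2|},
\]
where
\[
I_0=\int_{|z|_v\leq c_v}dz,\qquad I_1=\int_{|z|_v\leq c_v}|z|_v^{1/m-1}dz,\qquad I_2=\int_{\phi_v/c_v\leq|z|_v\leq c_v}\frac{dz}{|z|_v}.
\]
For a prime with $c_p=1$ we have $\phi_p=p^{-l_p(s)}$, so that
\[
I_0=1,\qquad I_1\leq(1-2^{-1/m})^{-1},\qquad I_2\leq1+l_p(s).
\]
At the finitely many other places we have $I_0,I_1\lesssim1$ and $I_2\lesssim1+l_v(s)$. For $v=\infty$ this uses $|\Phi(s)|\geq1$, which gives $\phi_\infty\geq H(s)^{-b}$.

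Over $\C$, the same argument with squared densities bounds the integral of $|\Omega_s|_\C$ by a constant times $(1+h(s))^ne^{-2\lambda_\infty(s)}$. Summing over the sets $V$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
Both $M$ and $-M$ are bounded above by a multiple of $\Div\Phi$. Hence there is an integer $q_0\geq1$ such that $\lambda_p(s)=0$ whenever $p\nmid q_0\Phi(s)$. Put $q(s)=q_0|\Phi(s)|$, so that $q(s)\lesssim H(s)^b$. If $q$ is a multiple of $q(s)$, then Lemma~\ref{lem:local} gives
\[
\vol_\infty(\Omega_s)\prod_{p\mid q}\vol_p(\Omega_s)\leq C^{\omega(q)+1}\,(1+h(s))^n\,d(|\Phi(s)|)^n\,e^{-h_M(s)} .
\]
Since $M$ is nef, (H3) shows that the right-hand side is $\lesssim_\eps(qH(s))^\eps$.
\end{proof}

\section{Upper bound: proof of Theorem \ref{thm:main}}\label{sec:upper}

Define a measure $\mu_\C$ on $X(\C)$ by squaring the density in \eqref{eq:mu}, and define $\vol_v(\mu)$ as in \eqref{eq:vol}. Put
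\[
\tau^*(X):=L^*(X)\vol_\infty(\mu)\prod_p\frac{\vol_p(\mu)}{L_p(X)} .
\]
This is again independent of $\theta$, and $\tau(X)\leq\tau^*(X)$. We prove Theorem~\ref{thm:main} in the following stronger form.

\begin{thm}\label{thm:strong}
The bound \eqref{eq:main} holds with $\tau^*(X)$ in place of $\tau(X)$.
\end{thm}

Fix $\rho$ and $\eps$, and let $\cF_\rho=\{X\in\cF:\delta(X)\geq\rho\}$. The members of $\cF$ have finitely many Hilbert polynomials, so they are rational points of a projective scheme, a finite union of Hilbert schemes. Let $Z$ be a closed subvariety of this scheme in which the points of $\cF_\rho$ are Zariski dense. By Noetherian induction, it suffices to prove the bound for the rational points of a dense open subset $S\subset Z$, which may depend on $\eps$. Note that $Z$ is geometrically integral, since its rational points are dense.

Let $\cX\to Z$ be the universal family. We take $S$ smooth and affine, such that the fibers over $S$ are smooth and geometrically integral. The line bundle $\omega_{\cX/S}^{m_0}(m_0r)$ and its inverse have non-zero sections on a dense set of fibers. By semicontinuity, this bundle is trivial on the generic fiber. After shrinking $S$, it has a nowhere vanishing section $\theta$, which we use to define $\mu_v$ on every fiber.

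A smooth subvariety is determined by its Chow form, so Lemma~\ref{lem:heights} gives
\begin{equation}\label{eq:compare}
h(s)\lesssim1+h(X_s)\qquad(s\in S(\Q)),
\end{equation}
where $h(X)=\log H(X)$. This holds for any quasi-projective embedding of $S$.

\subsection{The primes of good reduction}

\begin{lem}\label{lem:good}
There are positive integers $q_1(s)\lesssim H(X_s)^{O(1)}$, for $s\in S(\Q)$, such that for every $\eps'>0$ and every positive multiple $q$ of $q_1(s)$,
\[
\tau^*(X_s)\lesssim_{\eps'}q^{\eps'}\vol_\infty(\mu)\prod_{p\mid q}\vol_p(\mu).
\]
\end{lem}

\begin{proof}
Embed $S$ as a closed subvariety of an affine space. For some integer $q_0\geq1$, the variety $S$, the smooth family $\cX\subset\PP^{N-1}\times S$ and the nowhere vanishing section $\theta$ all extend over $\Z[1/q_0]$. Let $q_1(s)$ be $q_0$ times the least common denominator of the coordinates of $s$. It has the stated size by \eqref{eq:compare}.

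Write $X=X_s$. The Betti numbers of $X$ do not depend on $s$. Since $X$ is Fano, we have $H^1(X_{\overline\Q},\Q_\ell)=0$ and $H^2(X_{\overline\Q},\Q_\ell(1))=\Pic(X_{\overline\Q})\otimes\Q_\ell$.

Let $p\nmid q_1(s)$. Then $X$ has a smooth model over $\Z_p$ on which $\theta$ is a generator, so $\vol_p(\mu)=p^{-n}\#X(\mathbb F_p)$. The Galois action on $\Pic(X_{\overline\Q})$ is unramified at $p$; let $a_p\in\Z$ be the trace of Frobenius. By the trace formula, Poincar\'e duality and Deligne's bounds,
\[
\vol_p(\mu)=1+a_p/p+O(p^{-3/2}),\qquad L_p(X)^{-1}=1-a_p/p+O(p^{-2}).
\]
Hence the product of $\vol_p(\mu)/L_p(X)$ over $p\nmid q$ is $O(1)$. For every $p$ we have $L_p(X)^{-1}\leq2^{b_2}$, where $b_2$ is the Picard rank. These factors contribute at most $2^{b_2\omega(q)}$ over $p\mid q$.

It remains to bound $L^*(X)$. The Galois group acts on $\Pic(X_{\overline\Q})$ through a finite subgroup of $\mathrm{GL}_{b_2}(\Z)$. So the splitting field has bounded degree. It is unramified outside $q_1(s)$, and hence its discriminant is $\lesssim q_1(s)^{O(1)}$. By Artin's induction theorem, $L^*(X)$ is a product of rational powers of residues of Dedekind zeta functions of its subfields. The exponents are bounded, since only finitely many groups and rational representations occur. By the Brauer--Siegel theorem for fields of bounded degree, each residue and its inverse are $\lesssim q^{\eps'}$ for every $\eps'>0$. The lemma follows.
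\end{proof}

\subsection{A small basis}
Let $R_k$ be the space of forms of degree $k$ in $N$ variables. Take $k$ so large that, for all $s\in Z$, the map $R_k\to H^0(X_s,kA)$ is surjective and its target has dimension $N_k=ek^n/n!+O(k^{n-1})$, given by the Hilbert polynomial. For $s\in S(\Q)$, let $I_k(s)\subset R_k$ be the kernel. Let $H_k(s)$ be the height of the Pl\"ucker point of $I_k(s)$, with respect to the monomial basis.

\begin{lem}\label{lem:hilbert}
For all large $k$ and all $s\in S(\Q)$,
\[
\frac{\log H_k(s)}{kN_k}=\left(\frac1{(n+1)e}+O\Big(\frac1k\Big)\right)h(X_s)+O_k(1),
\]
where the constant in $O(1/k)$ is independent of $k$ and $s$.
\end{lem}

\begin{proof}
The Pl\"ucker line bundle pulls back to $\det\pi_*\cO_\cX(k)$ on $Z$. Fix height functions for the bundles $\Lambda_i$ of Theorem~\ref{thm:KM}. Then
\[
\log H_k(s)=\sum_{i=0}^{n+1}\binom kih_{\Lambda_i}(s)+O_k(1).
\]
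We have $h_{\Lambda_{n+1}}(s)=h(X_s)+O(1)$, and $|h_{\Lambda_i}(s)|\lesssim1+h(X_s)$ by \eqref{eq:compare}. Hence $\log H_k(s)=(k^{n+1}/(n+1)!+O(k^n))h(X_s)+O_k(1)$. Now divide by $kN_k$.
\end{proof}

\begin{lem}\label{lem:basis}
Fix a large $k$. For each $s\in S(\Q)$ there are forms $G_1,\dots,G_{N_k}\in R_k$, with integer coefficients of size $\lesssim_kH_k(s)$, which restrict to a basis of $H^0(X_s,kA)$ and whose product $G$ satisfies
\begin{equation}\label{eq:small}
|G(x)|\lesssim_kH_k(s)^{-1}\|x\|^{kN_k}\qquad\text{for }[x]\in X_s(\C).
\end{equation}
\end{lem}

\begin{proof}
Give $R_k\otimes\R$ the Euclidean norm for which the monomials are orthonormal. Write $I=I_k(s)\otimes\R$, and let $I_\Z$ be the lattice of integer forms in $I$. Its covolume is $\asymp_kH_k(s)$. So the orthogonal projection of the lattice of all integer forms to $I^\perp$ is a lattice of covolume $\asymp_kH_k(s)^{-1}$.

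Let $g_1,\dots,g_{N_k}$ be linearly independent vectors realizing its successive minima. Minkowski's second theorem gives $\prod_i|g_i|\lesssim_kH_k(s)^{-1}$. Moreover $|g_i|\leq1$, since the projections of the monomials span $I^\perp$.

All non-zero vectors of $I_\Z$ have length at least $1$. By Minkowski's theorem again, its successive minima, and hence its covering radius, are $\lesssim_kH_k(s)$. We may therefore lift $g_i$ to an integer form $G_i$ of size $\lesssim_kH_k(s)$. These forms are a basis modulo $I$. Finally, $G_i-g_i$ vanishes on $X_s$, so there $|G_i(x)|=|g_i(x)|\lesssim_k|g_i|\,\|x\|^k$. This gives \eqref{eq:small}.
\end{proof}

\subsection{Completion to a Calabi--Yau pair}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
We first fix the parameters. The set $S$ contains a point of $\cF_\rho$. By Theorem~\ref{thm:delta}(2), the geometric generic fiber $X_{\mathrm{gen}}$ therefore satisfies $\delta(X_{\mathrm{gen}};A)\geq\rho r$. Choose a rational number $t$ with $0<t<\rho r$, close to $\rho r$, and then choose $k$ large. By Theorem~\ref{thm:delta}(1) and Lemma~\ref{lem:hilbert}, we can do this so that $\delta_k(X_{\mathrm{gen}};A)>t$ and
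\begin{equation}\label{eq:gain}
H_k(s)^{-t/(kN_k)}\lesssim H(X_s)^{-\frac{\rho r}{(n+1)e}+\frac\eps2}\qquad(s\in S(\Q)).
\end{equation}
From now on $t$ and $k$ are fixed, and all constants may depend on them.

Consider the tuples $(s,G_1,\dots,G_{N_k})\in S\times R_k^{N_k}$ for which the $G_i$ restrict to a basis of $H^0(X_s,kA)$ and the pair $(X_s,\frac t{kN_k}\sum_i\Div G_i)$ is not klt. They form a locally closed set. Its image in $S$ is constructible and misses the generic point. After shrinking $S$, there are no such tuples.

Next we construct finitely many klt families. Let $W\subset S\times R_{kN_k}$ be the open set of those $(s,G)$ for which $G|_{X_s}\neq0$ and $(X_s,\frac t{kN_k}\Div G)$ is klt. Fix an integer $j>r$. For an integer form $G_0$ of degree $j$, let $W(G_0)\subset W$ be the open set on which $G_0|_{X_s}\neq0$ and
\[
\Big(X_s,\ \frac t{kN_k}\Div G+\frac{r-t}j\Div G_0\Big)
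\]
is klt. Since $0<(r-t)/j<1$ and integer forms are Zariski dense in $R_j$, the sets $W(G_0)$ cover $W$. So finitely many of them cover $W$, and we keep only these.

Choose a multiple $m$ of $m_0$ such that $a=mt/(kN_k)$ and $a_0=m(r-t)/j$ are integers. Then $akN_k+a_0j=mr$. Hence
\[
\sigma:=G^aG_0^{a_0}\,\theta^{-m/m_0}
\]
is a section of the $m$-th power of the relative anticanonical bundle. It defines a klt family over $W(G_0)$.

Now let $s\in S(\Q)$, and let $G$ be the product given by Lemma~\ref{lem:basis}. The point $w=(s,G)$ lies in $W$, hence in one of the sets $W(G_0)$. Comparing \eqref{eq:mu} with the definition of $\Omega_w=1/\sigma_w$, we find
\[
\mu_v=\left(\frac{|G(x)|_v}{\|x\|_v^{kN_k}}\right)^{t/(kN_k)}\left(\frac{|G_0(x)|_v}{\|x\|_v^j}\right)^{(r-t)/j}|\Omega_w|_v .
\]
The same holds over $\C$ with the two factors squared. At a prime $p$ both factors are at most $1$, because $G$ and $G_0$ have integer coefficients. At infinity the second factor is bounded, and the first is controlled by \eqref{eq:small}. Thus
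\begin{equation}\label{eq:domination}
\vol_p(\mu)\leq\vol_p(\Omega_w),\qquad\vol_\infty(\mu)\lesssim H_k(s)^{-t/(kN_k)}\vol_\infty(\Omega_w).
\end{equation}

Let $q=q_1(s)\,q(w)$, with $q(w)$ as in Theorem~\ref{thm:CY}. By \eqref{eq:compare} and Lemmas \ref{lem:hilbert}, \ref{lem:basis} and \ref{lem:good}, we have $qH(w)\lesssim H(X_s)^C$ for some constant $C$. Lemma~\ref{lem:good}, \eqref{eq:domination} and Theorem~\ref{thm:CY} give, for every $\eps'>0$,
\begin{align*}
\tau^*(X_s)&\lesssim q^{\eps'}H_k(s)^{-t/(kN_k)}\vol_\infty(\Omega_w)\prod_{p\mid q}\vol_p(\Omega_w)\\
&\lesssim H_k(s)^{-t/(kN_k)}H(X_s)^{2C\eps'} .
\end{align*}
We take $\eps'=\eps/(4C)$ and conclude by \eqref{eq:gain}.
\end{proof}

\section{Finiteness, sharpness and hypersurfaces}\label{sec:cons}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
For $n\geq2$, Theorem~\ref{thm:delta}(3) gives $\delta(X)=\delta(X;A)/r\geq(n+1)/(er)$. This also holds for $n=1$, where $\delta(X)=1$ and $er=2$. Apply Theorem~\ref{thm:main} with $\rho=\min\{1,(n+1)/(er)\}$. Item (1) follows because there are finitely many Chow forms of bounded height, and Item (2) follows from Lemma~\ref{lem:heights}.
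\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
The condition $\tau(X_0)>0$ says that $X_0$ has points over every $\Q_v$, so it does not depend on the coordinates. We may thus assume that $X_0$ contains no coordinate point. For large $B$, choose distinct primes $p_1,\dots,p_N\in[B,2B]$. Put $g=\operatorname{diag}(p_1,\dots,p_N)$ and $X=gX_0$.

Transport $\theta$ from $X_0$ to $X$. Under the isomorphism $g$, the measure $\mu_v$ is multiplied by $(\|x\|_v/\|gx\|_v)^r$. This factor is at least $1$ at every prime, and at least $(2B)^{-r}$ at infinity. Hence
\[
\tau(X)\geq(2B)^{-r}\tau(X_0).
\]

Let $\mathrm{Ch}(u_0,\dots,u_n)$ be the Chow form of $X_0$, with coprime integer coefficients. It is homogeneous of total degree $(n+1)e$, and the Chow form of $X$ is $\mathrm{Ch}(gu_0,\dots,gu_n)$. We claim that the latter has coprime coefficients. Only the primes $p_i$ need to be checked. Since the $i$-th coordinate point is not on $X_0$, a general $(n+1)$-tuple of hyperplanes through it has no common point on $X_0$. So $\mathrm{Ch}$ contains a monomial which does not involve the $i$-th coordinate of any $u_j$. For large $B$, the coefficient of this monomial in the new form is prime to $p_i$. This proves the claim.

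It follows that $H(X)\geq B^{(n+1)e}$. Therefore $\tau(X)\geq2^{-r}\tau(X_0)H(X)^{-r/((n+1)e)}$, and $H(X)\to\infty$ as $B\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Here $n=N-2$, $e=d$ and $r=N-d$. The Chow form of $X_F$ is $F(u_0\wedge\dots\wedge u_n)$, so $H(X_F)\asymp\|F\|$. Note that $\frac{N-d}{d(N-1)}\geq\frac1{d^2}$, because $(d-1)(N-d-1)\geq0$. Apply Theorem~\ref{thm:strong} with $\rho=1$ in the K-semistable case, and with $\rho$ as in the proof of Corollary~\ref{cor:finite} otherwise. We obtain
\begin{equation}\label{eq:hypstar}
\tau^*(X_F)\lesssim\|F\|^{-\gamma+\eps},
\end{equation}
which gives Item (1).

For Item (2), take $\theta$ to be the Poincar\'e residue of $F$. Splitting $\Z_p^N$ according to the valuation of a vector gives the standard identity
\[
\sigma_p=\frac{1-p^{-1}}{1-p^{-(N-d)}}\,\mu_p(X_F(\Q_p)).
\]
As $N\geq5$, the Picard group of $X_{F,\overline\Q}$ is generated by $A$. So $L_p(X_F)^{-1}=1-p^{-1}$ and $L^*(X_F)=1$. As $N-d\geq2$, we get
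\begin{equation}\label{eq:series}
\tau(X_F)=\frac{\mu_\infty(X_F(\R))\,\mathfrak S(F)}{\zeta(N-d)},\qquad\tau^*(X_F)=\frac{\vol_\infty(\mu)\,\mathfrak S(F)}{\zeta(N-d)} .
\end{equation}
In a standard affine chart, where all coordinates have absolute value at most $1$, the measure $\mu_\C$ is the Euclidean volume of $X_F(\C)$ divided by the squared length of the gradient of $F$. The gradient has length $\lesssim\|F\|$ there. The Fubini--Study volume of $X_F(\C)$ depends only on $N$ and $d$. Hence $\vol_\infty(\mu)\geq\mu_\C(X_F(\C))^{1/2}\gtrsim\|F\|^{-1}$. Item (2) now follows from \eqref{eq:hypstar} and \eqref{eq:series}.

For optimality, let $X_0$ be the hypersurface $-x_1^d+x_2^d+\dots+x_N^d=0$. It has a rational point and contains no coordinate point. It is K-semistable, being geometrically a Fermat hypersurface (see \cite{AZ23} for references). The proof of Proposition~\ref{prop:sharp} produces the forms
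\[
F=-(P/p_1)^dx_1^d+\sum_{i=2}^N(P/p_i)^dx_i^d,\qquad P=p_1\cdots p_N,
\]
and shows that $\tau(X_F)\gtrsim\|F\|^{-\frac{N-d}{d(N-1)}}$. The forms $F/\|F\|$ stay in a compact set of nonsingular real forms, so $\mu_\infty(X_F(\R))\lesssim\|F\|^{-1}$. In the range of Item (2), \eqref{eq:series} then gives $\mathfrak S(F)\gtrsim\|F\|^{1-\frac{N-d}{d(N-1)}}$.
\end{proof}

\end{document}
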